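\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AAA}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\W}{\mathcal W}
\newcommand{\TT}{\mathcal T}
\newcommand{\SSS}{\mathcal S}
\newcommand{\Pc}{\mathrm{Pc}}
\newcommand{\Th}{\mathrm{Th}_{\forall\exists}}
\title[Virtual retracts and elementary equivalence]{Being a virtual retract of a right-angled Artin group is preserved under elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a finitely generated group with the same first-order theory as a virtual retract of a right-angled Artin group is again such a virtual retract. In particular, every finitely generated group elementarily equivalent to a virtually compact special group is finitely presented, satisfies a quadratic isoperimetric inequality, and is virtually special. No form of hyperbolicity is assumed.
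\end{abstract}
\maketitle

\section{Introduction}

The solution of Tarski's problem by Sela \cite{Sel06} and by Kharlampovich and Myasnikov \cite{KM06} shows that first-order logic cannot tell non-abelian free groups apart, nor distinguish them from most closed surface groups. It does, however, remember negative curvature. The following theorem is due to Andr\'e \cite{And20}; its first assertion had been obtained by Sela \cite{Sel09} for torsion-free groups.

\begin{te}[Sela, Andr\'e]\label{andre}
Let $G$ be a finitely generated group elementarily equivalent to a hyperbolic group $\Gamma$. Then $G$ is hyperbolic. If $\Gamma$ acts geometrically on a $\mathrm{CAT}(0)$ cube complex, so does $G$.
\end{te}

By Agol's theorem \cite{Ago13}, the groups in the second assertion are the hyperbolic groups that are \emph{virtually compact special}: a subgroup of finite index is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW08}. Many virtually compact special groups are not even relatively hyperbolic. This is the case for many right-angled Artin and Coxeter groups, and for products of limit groups or of hyperbolic $3$-manifold groups \cite{Wis21}. We ask what remains of Theorem \ref{andre} for them.

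Call a group a \emph{virtual retract of a right-angled Artin group} if one of its finite-index subgroups is isomorphic to a retract of a finite-index subgroup of a finitely generated right-angled Artin group. Every virtually compact special group has this property \cite{HW08}. Our main result says that it is a first-order invariant.

\begin{te}\label{main}
Let $\Gamma$ be a virtual retract of a right-angled Artin group, and let $G$ be a finitely generated group with $\Th(\Gamma)\subset\Th(G)$. Then $G$ is a virtual retract of a right-angled Artin group.
\end{te}

Finiteness properties and isoperimetric inequalities pass to retracts and are commensurability invariants. This gives the following.

\begin{co}
A finitely generated group elementarily equivalent to a virtually compact special group is finitely presented, is of type $F_\infty$, has at most quadratic Dehn function, and is linear over $\Z$. It has a finite-index subgroup isomorphic to an undistorted subgroup of a right-angled Artin group.
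\end{co}

Theorem \ref{main} is deduced from a description of the solutions of equations.

\begin{te}\label{param}
Let $A$ be a right-angled Artin group and $G$ a finitely generated group. There are finitely many homomorphisms $\eta_i:G\to T_i$, with $T_i$ virtually compact special, such that every homomorphism $G\to A$ factors through some $\eta_i$.
\end{te}

\subsection*{Some remarks}
The universal theory is not enough in Theorem \ref{main}. The kernel of the map $F_2\times F_2\to\Z$ sending the four generators to $1$ contains $F_2\times F_2$, so the two groups have the same universal theory. This kernel is finitely generated but not finitely presented.

The closest earlier result is due to Casals-Ruiz and Kazachkov \cite{CK15}, who proved Theorem \ref{param} with \emph{graph towers} in place of virtually compact special groups. Graph towers are finitely presented, so the finite presentability of $G$ in Theorem \ref{main} can also be obtained by combining their theorem with the argument of Section \ref{logic}. Our groups $T_i$ are built from the same kinds of floors as theirs. What is new in Theorem \ref{param} is that they are special, and our proof does not use their version of the Makanin--Razborov process. The finitely generated groups elementarily equivalent to a right-angled Artin group were described in \cite{CKN} for Droms groups, which are built from $\Z$ by free products and by direct products with $\Z$.

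On one point we fall short of an exact analogue of Theorem \ref{andre}. When $\Gamma$ is virtually compact special, we do not prove that $G$ acts \emph{cocompactly} on a $\mathrm{CAT}(0)$ cube complex. We do not know whether every virtual retract of a right-angled Artin group is virtually compact special.

\subsection*{Strategy of proof}
The proof of Theorem \ref{andre} analyses the JSJ decomposition of $G$. We avoid studying $G$ directly. The assertion that every homomorphism $G\to A$ factors through one of finitely many finitely presented groups is a $\forall\exists$-sentence. If this sentence holds in $G$, applying it to the identity makes $G$ a retract of one of these groups. This is a variant of the familiar link between algebraic closedness and retractions (see \cite{MR14}).

To prove Theorem \ref{param}, we lift equations from $A$ to free groups (Section \ref{lift}), following Diekert and Muscholl \cite{DM06} and in the spirit of the canonical representatives of Rips and Sela \cite{RS95}. The classical Makanin--Razborov diagrams then describe all solutions in terms of modular automorphisms. It remains to realize all these automorphisms at once in a single extension of the target, within a suitable class of special groups. This class is introduced in Section \ref{adm}.

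\subsection*{A new phenomenon in higher rank}
When a surface group is mapped to a free group, commutation is transitive on its image. In a special group, the image may lie in a product, and the curves of the surface may have large and unrelated centralizers. We prove in Section \ref{surf} that, once the image is irreducible and non-abelian, the surface can be cut into pieces of Euler characteristic $-1$ along curves whose centralizers are as small as possible. This is the technical heart of the paper.

\section{Preliminaries}

We write $C(E)$, or $C_T(E)$, for the centralizer of a subset $E$ of a group $T$.

\subsection{The elementary theory of groups}\label{noeth}
We denote by $\Th(G)$ the set of sentences true in $G$ of the form $\forall\bar x\,\exists\bar y\,\varphi(\bar x,\bar y)$, with $\varphi$ quantifier-free. We use the following consequence of the Hilbert basis theorem. If $\Gamma$ is linear and $G$ is finitely generated, there is an epimorphism $\hat G\to G$, with $\hat G$ finitely presented, such that every homomorphism $\hat G\to\Gamma$ factors through $G$.

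\subsection{Right-angled Artin groups}\label{raag}
Let $A$ be the right-angled Artin group of a finite graph with vertex set $V$. It is linear over $\Z$. The \emph{support} of a word is the set of vertices occurring in it. Two subsets of $V$ are \emph{orthogonal} if they are disjoint and every vertex of one is adjacent to every vertex of the other.

A \emph{parabolic subgroup} is a conjugate of a subgroup generated by vertices. It is \emph{irreducible} if it is non-trivial and is not a direct product of two non-trivial parabolic subgroups. We use the following facts.
\begin{itemize}
\item Parabolic subgroups are closed under taking roots, and their chains have bounded length. Every subset $E$ lies in a least parabolic subgroup $\Pc(E)$. The normalizer of a parabolic subgroup $Q$ is $Q\times Q^\perp$, with $Q^\perp$ parabolic \cite{AM15}.
\item If $W$ is a subgroup and $\Pc(W)$ is irreducible, then $\Pc(W)=\Pc(w)$ for some $w\in W$ \cite[\S6]{MO15}.
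\item If $\Pc(g)=Q_1\times\dots\times Q_k$ with $Q_i$ irreducible, and $g=g_1\cdots g_k$ accordingly, then $C(g)=\langle \sqrt{g_1}\rangle\times\dots\times\langle\sqrt{g_k}\rangle\times\Pc(g)^\perp$, where $\sqrt{g_i}$ is the maximal root of $g_i$ \cite{Ser89}.
\item Two elements that do not commute generate a free group of rank $2$ \cite{Bau81}. If $x^2y^2=z^2$, then $x,y,z$ commute \cite{CW04}.
\end{itemize}

\subsection{Special cube complexes}\label{cubes}
Let $T$ be the fundamental group of a compact non-positively curved cube complex $X$. A subgroup $K$ is \emph{convex-cocompact} if it acts cocompactly on a convex subcomplex $Y$ of $\widetilde X$. Every finite union of $K$-orbits then lies in such a subcomplex. If $K'$ acts cocompactly on a convex subcomplex $Y'$, then $K\cap K'$ acts cocompactly on the gate projection of $Y'$ to $Y$; in particular $K\cap K'$ is convex-cocompact. See \cite{Hag08} and \cite[\S2]{Fio23}.

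If $X$ is special, then $T$ is a convex-cocompact subgroup and a virtual retract of a right-angled Artin group \cite{HW08}. A hyperplane \emph{inter-osculates} with a subcomplex $Y$ if it crosses $Y$ and is also dual to an edge that has a vertex in $Y$ but is not contained in $Y$.

\begin{te}[{Shepherd \cite[Corollary 4.8]{She23}}]\label{shep}
Let $Y_1,\dots,Y_n\to X$ be local isometries of compact virtually special cube complexes. There is a finite regular special cover of $X$ in which all elevations of the $Y_i$ are embedded and inter-osculate with no hyperplane.
\end{te}

\subsection{Makanin--Razborov diagrams}
A \emph{marked surface} is a compact connected surface $\Sigma$ with a non-empty finite set of marked points, exactly one of which lies on each boundary component. Its mapping classes fix the boundary and the marked points. A \emph{cocycle} on $\Sigma$ with values in a group $T$ is a morphism to $T$ from the fundamental groupoid based at the marked points. Its \emph{boundary values} are the images of the boundary loops.

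We view a splitting $\Lambda$ of a group $L$ as a finite graph of spaces with three kinds of vertices:
\begin{itemize}
\item rigid vertices, one of which carries the base point;
\item abelian vertices, whose groups are finitely generated and free abelian;
\item marked surfaces, to which edges are attached along boundary components or at marked points.
\end{itemize}
An automorphism of $L$ is \emph{modular} if it is induced by an automorphism of the fundamental groupoid of the following form. It is the identity on rigid vertex groups. It acts on each abelian vertex group by an automorphism fixing the incident edge groups, and on each surface by a mapping class. It multiplies each edge, at each rigid or abelian endpoint, by an element of the vertex group centralizing the edge group.

\begin{te}[Razborov, Kharlampovich--Myasnikov, Sela]\label{MR}
Let $Z$ be a finite set with $|Z|\geq2$, and let $L$ be a finitely generated group equipped with a homomorphism from $F(Z)$. There are finitely many sequences of epimorphisms
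\[L\xrightarrow{\pi_1}L_1\xrightarrow{\pi_2}\cdots\xrightarrow{\pi_k}L_k=F(Z)*F_n,\]
compatible with $F(Z)$, and splittings of the $L_i$ with $F(Z)$ in the base vertex group, with the following property. Let $\FF$ be a free group with a basis containing $Z$. Every homomorphism $L\to\FF$ that is the identity on $Z$ can be written, for one of these sequences, as
\[\psi\circ\pi_k\circ\sigma_{k-1}\circ\pi_{k-1}\circ\dots\circ\sigma_1\circ\pi_1,\]
where $\sigma_i$ is a modular automorphism of $L_i$ and $\psi:L_k\to\FF$ is the identity on $Z$.
\end{te}

This is the Makanin--Razborov diagram with coefficients; see \cite{Raz84,KM98,Sel01}, and \cite[\S4]{Per11} for the relative shortening argument. The splittings are Grushko decompositions relative to $F(Z)$, refined by the abelian JSJ decompositions of the factors. The construction only involves kernels. Therefore inner automorphisms of the free factors are not needed, and the rank of $\FF$ is irrelevant because $F(Z)*F_m$ embeds in $F(Z)*F_2$.

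\section{How to lift equations to a free group}\label{lift}

From now on we fix a right-angled Artin group $A$ with vertex set $V$. In this section, ``bounded'' means bounded in terms of $|V|$. The normal form in the first lemma is a version of the one in \cite{DM06}.

\begin{lem}\label{DM}
One can choose a reduced word $\nu(g)\in F(V)$ for each $g\in A$ so that $\nu(g^{-1})=\nu(g)^{-1}$, and so that each $\nu(g)\nu(h)\nu(gh)^{-1}$ is a product of boundedly many conjugates of commutators of words with orthogonal supports.
\end{lem}

\begin{proof}
Call \emph{swap} the exchange of two consecutive subwords with orthogonal supports. We can write $g=uc$, $h=c^{-1}v$ and $gh=uv$ without cancellation. So it suffices to arrange that, when $|gh|=|g|+|h|$, boundedly many swaps transform $\nu(g)\nu(h)$ into $\nu(gh)$. We argue by induction on $|V|$.

The letters of $g$ are partially ordered: $k<k'$ if $k$ precedes $k'$ in every reduced word for $g$. The reduced words are the linear extensions of this order, and incomparable letters have distinct adjacent vertices. Fix $a\in V$, and let $a_1<\dots<a_m$ be the letters of $g$ equal to $a^{\pm1}$. Define the \emph{slot} of any other letter $k$ by
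\[s(k)=\#\{i: a_i=a^{-1},\ a_i<k\}+\#\{i: a_i=a,\ k\not<a_i\}.\]
This function is non-decreasing, and it lies between $\#\{i:a_i<k\}$ and $\#\{i:k\not<a_i\}$. Hence $g=g_0a_1g_1\cdots a_mg_m$, where $g_j$ consists of the letters in slot $j$. Put $\nu(g)=\nu(g_0)a_1\nu(g_1)\cdots a_m\nu(g_m)$. Inverting $g$ replaces $s$ by $m-s$, so $\nu$ commutes with inversion.

Now let $|gh|=|g|+|h|$. Each letter of $gh$ other than $a^{\pm1}$ has an old slot, read in $\nu(g)\nu(h)$, and a new slot, read in $\nu(gh)$. A letter of $g$ can change slot only if it belongs to the upward closed set $D$ of letters having no $a_i$ above them in $g$. For $k\in D$, both slots are determined by two sets: the letters of $g\setminus D$ below $k$, and the letters of $h$ above $k$. The first set depends only on which vertices occur among the letters $\leq k$ of $D$. The second depends only on which vertices occur among the letters $\geq k$ of $g$. The situation in $h$ is symmetric. So all slots have the same content in the two words, apart from boundedly many, among which we count the slot at the junction.

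Sort the letters of these exceptional slots into classes according to their old slot, their new slot, and the factor $g$ or $h$ they come from. These three data are monotone, so in either word the content of an exceptional slot is a product of classes. By induction, boundedly many swaps replace its normal form by the product of the normal forms of the classes. Our two words are then arrangements of the same boundedly many subwords, namely the classes and the stretches between exceptional slots. Two subwords that occur in opposite orders consist of mutually incomparable letters, so their supports are orthogonal. Boundedly many further swaps finish the proof.
\end{proof}

Let $S\subset V$ with $|S|\geq2$. A \emph{block} is a non-empty freely reduced word whose support is a proper subset of $S$. Let $\FF_S$ be the free group on symbols $[b]$, one for each block, with $[b^{-1}]=[b]^{-1}$. Evaluation defines a homomorphism $\FF_S\to F(S)$. A \emph{splitting relator} is a word $[b][b'][bb']^{-1}$, where $bb'$ is a block as written.

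\begin{lem}\label{blocks}
The evaluation has a set-theoretic section $\lambda:F(S)\to\FF_S$ such that $\lambda(g^{-1})=\lambda(g)^{-1}$, $\lambda(b)=[b]$ for every block $b$, and each $\lambda(g)\lambda(h)\lambda(gh)^{-1}$ is a product of boundedly many conjugates of splitting relators and their inverses.
\end{lem}

\begin{proof}
A \emph{window} of a reduced word $g$ is a minimal subword with support $S$. Cut $g$ after the first letter and before the last letter of each window. The pieces contain no window, so they are blocks. Let $\lambda(g)$ be the product of their symbols.

As before, it is enough to treat a product $gh$ without cancellation. Its windows are those of $g$, those of $h$, and those that straddle the junction. The vertex of the first letter of a window does not occur again in that window. So a straddling window begins at the last occurrence in $g$ of some vertex, and there are at most $|S|$ such windows. Thus $\lambda(g)\lambda(h)$ and $\lambda(gh)$ have a common refinement that involves at most $2|S|+1$ additional cuts. Each cut costs one splitting relator.
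\end{proof}

\begin{de}
A \emph{typed system} $\SSS$ consists of finitely many variables, each with a \emph{type} that is a non-empty subset of $V$, and finitely many relators in these variables. The type of a relator is the union of the types of its variables. A \emph{solution} assigns to each variable of type $S$ an element of $F(S)$, in such a way that the relators hold in the free group $F(V)$.

The group $G_\SSS$ is presented by the variables, the relators, and the commutators of variables of orthogonal types. Every solution induces a homomorphism $G_\SSS\to A$.
\end{de}

\begin{co}\label{typed}
Let $\hat G$ be finitely presented. There are finitely many typed systems $\SSS$, with homomorphisms $\hat G\to G_\SSS$, such that every homomorphism $\hat G\to A$ is the composition of one of them with the homomorphism induced by a solution.
\end{co}

\begin{proof}
Lift the images of the generators by $\nu$. By Lemma \ref{DM}, each relator $r$ of $\hat G$ becomes a product $\prod z_i[p_i,q_i]z_i^{-1}$, where $p_i$ and $q_i$ have orthogonal supports and the number of factors is bounded in terms of $|V|$ and $|r|$. Regard the generators and the $z_i$ as variables of type $V$, and the $p_i,q_i$ as variables whose types are their supports. Only finitely many systems arise.
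\end{proof}

\section{Admissible groups}\label{adm}

Let $\AAA$ be the right-angled Artin group with two generators of type $S$ for each non-empty $S\subset V$, two generators commuting when their types are orthogonal. If $\SSS$ has no relators, then $G_\SSS$ is a graph product of free groups and embeds in $\AAA$.

\subsection{Definition and first properties}
Let $T$ be the fundamental group of a compact non-positively curved cube complex $X$ whose hyperplanes are embedded and two-sided. For $g\in T$, let $\W(g)$ be the set of hyperplanes of $\widetilde X$ that cross an axis of $g$. We say that $g$ and $h$ are \emph{orthogonal}, and write $g\perp h$, if every hyperplane of $\W(g)$ crosses every hyperplane of $\W(h)$. For $E\subset T$, we denote by $E^\perp$ the set of elements orthogonal to all elements of $E$. A non-trivial subgroup $W$ is \emph{irreducible} if $\bigcup_{g\in W}\W(g)$ cannot be split into two non-empty mutually crossing parts. An element is irreducible if it generates an irreducible subgroup.

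\begin{de}
The group $T$, with the complex $X$, is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $X$ is compact and virtually special, with embedded two-sided hyperplanes;
\item[(A2)] $T$ is residually $\AAA$;
\item[(A3)] every element of $T$ is a product of pairwise orthogonal irreducible elements.
\end{itemize}
An \emph{admissible extension} of $T$ is an admissible group containing $T$ whose complex contains $X$ as a locally convex subcomplex.
\end{de}

Right-angled Artin groups that embed in $\AAA$ are admissible. Passing to an admissible extension does not affect orthogonality or irreducibility in $T$.

Under (A1), we fix a normal subgroup $T_0$ of finite index that is convex-cocompact in a right-angled Artin group $B$. For $E\subset T$, we let $\Pc(E)$ be the least parabolic subgroup of $B$ containing a non-trivial power of each element of $E$. Then $g\perp h$ if and only if $\Pc(g)\subset\Pc(h)^\perp$, and a subgroup $W$ is irreducible if and only if $\Pc(W)$ is.

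\begin{lem}\label{basic}
Suppose that $T$ satisfies {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item Two elements that do not commute generate a free group of rank $2$. Hence roots are unique, $C(g^n)=C(g)$ for $n\neq0$, and $[g,hgh^{-1}]=1$ implies $[g,h]=1$.
\item We have $g\perp h$ if and only if $g$ stabilizes every hyperplane of $\W(h)$. Each $E^\perp$ is a convex-cocompact subgroup that commutes with $E$ and is closed under taking roots. Chains of such subgroups have bounded length.
\item Cyclic irreducible subgroups are convex-cocompact, and so are products of pairwise orthogonal convex-cocompact subgroups.
\item Every element has a non-zero power that is a product of pairwise orthogonal irreducible elements.
\end{enumerate}
\end{lem}

\begin{proof}
(1) holds in $\AAA$, hence in $T$.

(2) If $g\perp h$, then powers of $g$ and $h$ commute, so $g$ commutes with $h$. The hyperplanes of $\W(h)$ that lie in a given $T$-orbit form a bi-infinite chain, which $g$ translates. A power of $g$ acts trivially on this chain, so $g$ does too. The converse holds in $B$. The other assertions follow from the equality $E^\perp\cap T_0=\Pc(E)^\perp\cap T_0$.

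(3) holds in $B$, and convex-cocompactness is insensitive to finite index.

(4) Let $g=g_1\cdots g_k\in T_0$ be decomposed as in Section \ref{raag}. The intersection of $T_0$ with $\langle g_1,\dots,g_k\rangle\cong\Z^k$ is convex-cocompact and contains $g$, so it has finite index in $\Z^k$.
\end{proof}

In an admissible group the factors in (A3) are unique, by uniqueness of roots. We call them the \emph{components} of the element.

\begin{lem}\label{irr}
Let $T$ be admissible.
\begin{enumerate}
\item An element that commutes with $g$ commutes with the components of $g$. If $w$ is irreducible, then $C(w)=\langle\sqrt w\rangle\times w^\perp$. If $w,w'$ are irreducible and do not commute, then $C(w)\cap C(w')=w^\perp\cap w'^\perp$.
\item Every subgroup $W$ lies in a product $W_1\times\dots\times W_k$ of pairwise orthogonal irreducible subgroups, onto each of which it projects, with $C(W)\subset C(W_i)$.
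\item Let $W$ be irreducible. It contains an irreducible element $w$ with $w^\perp=W^\perp$. If $W$ is abelian, it is cyclic. Otherwise $C(W)=W^\perp$, and for every component $v$ of an element of $W$, the centralizer of the set of $W$-conjugates of $v$ is $W^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An element of $C(g)$ permutes the components of $g$, so it commutes with them by Lemma \ref{basic}(1). By the description of centralizers in $B$, a component of an element of $C(w)$ is either orthogonal to $w$ or has a common power with $w$. This gives the formula for $C(w)$. If an element of $C(w)\cap C(w')$ had a power of $\sqrt w$ as a component, then $w'$ would commute with $w$.

(2) Write $\Pc(W)=Q_1\times\dots\times Q_k$ with $Q_i$ irreducible. For $g\in W$, let $p_i(g)$ be the product of the components of $g$ that have a power in $Q_i$. The groups $W_i=\langle p_i(W)\rangle$ are pairwise orthogonal, so their product is direct and the $p_i$ are homomorphisms. Moreover $\Pc(W_i)=Q_i$.

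(3) Choose $w\in W$ with $\Pc(w)=\Pc(W)$. If $W$ centralizes $w$, then $W\subset\langle\sqrt w\rangle$ by (1), since no component of an element of $W$ lies in $W^\perp$. Otherwise $w$ fails to commute with one of its $W$-conjugates, and $C(W)=W^\perp$ by (1). In that case $v\notin C(W)$, so by (1) an element centralizing the set $N$ of $W$-conjugates of $v$ is orthogonal to $N$. The subgroup $\Pc(N)$ of $\Pc(W)$ is normalized by $W\cap T_0$. As $\Pc(W)$ is irreducible, the two are equal, and $N^\perp=W^\perp$.
\end{proof}

The next statement is a form of Baumslag's big powers argument \cite{Bau62}.

\begin{lem}\label{big}
Let $T$ be admissible, let $w$ be a component of $c\in T$, and let $m_1,\dots,m_k$ be non-zero integers, with $k\geq1$. The following hold for all large $n$.
\begin{enumerate}
\item If $g_1,\dots,g_{k-1}\notin C(w)$, then $g_0c^{nm_1}g_1\cdots c^{nm_k}g_k$ lies outside any given left coset of $w^\perp$.
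\item If $g_1,\dots,g_k\notin C(w)$, then $g_1c^{nm_1}\cdots g_kc^{nm_k}$ has a component $w'$ such that $w'^\perp\subset w^\perp\cap g_1w^\perp g_1^{-1}$. Moreover $w'$ commutes with no element of a given finite subset of $T\setminus C(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\TT$ be the tree dual to a $T$-orbit of hyperplanes that meets $\W(w)$, and let $\ell$ be the axis of $w$ in $\TT$. The group $w^\perp$ fixes $\ell$ pointwise, so $c$ translates $\ell$ as $w$ does. Since $w$ is irreducible, two distant hyperplanes along $\ell$ are separated by a full period of $\W(w)$. An element of $B$ stabilizing both therefore lies in $\Pc(w)^\perp$. Hence the pointwise stabilizer of any long enough segment of $\ell$ is exactly $w^\perp$.

If $\ell\cap g\ell$ is long, then $w^{-1}gw^{\pm1}g^{-1}$ fixes a long segment of $\ell$. It then lies in $w^\perp$, so $gwg^{-1}$ commutes with $w$, and $g\in C(w)$. Thus $\ell\cap g\ell$ has uniformly bounded length for $g\notin C(w)$.

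The usual ping-pong in $\TT$ now shows that the element in (1) moves a point of $\ell$ arbitrarily far, which proves (1). It also shows that the element in (2) is hyperbolic, with an axis $\ell'$ that shares arbitrarily long segments with $\ell$ and with $g_1\ell$. Let $w'$ be its hyperbolic component. Then $w'^\perp$ fixes $\ell'$, which gives the inclusion. A given element $g$ commuting with $w'$ translates $\ell'$ by an amount independent of $n$. So $\ell\cap g\ell$ is long, and $g\in C(w)$.
\end{proof}

\subsection{Graphs of convex-cocompact subgroups}
The following criterion is close to the one used by Li \cite{Li26} for doubles.

\begin{prop}\label{graph}
Let $T=\pi_1X$ satisfy {\rm(A1)}. Let $K$ be the fundamental group of a finite graph of groups, and let $\rho:K\to T$ map each vertex group and each edge group isomorphically onto a convex-cocompact subgroup. Then $K$ is the fundamental group of a corresponding graph of cube complexes $Y$ satisfying {\rm(A1)}, and $\rho$ sends orthogonal elements to orthogonal elements. If $\rho$ maps a vertex group onto $T$, its vertex space can be taken to be $X$.
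\end{prop}

\begin{proof}
Choose equivariantly a convex subcomplex of $\widetilde X$ for each edge of the Bass--Serre tree, cocompact under the image of its stabilizer. Then do the same for the vertices, taking subcomplexes large enough to contain those of the incident edges. This gives compact complexes $Y_v$ and $Y_e$ with local isometries $Y_e\to Y_v\to X$. Let $Y$ be the union of the $Y_v$ and the $Y_e\times[0,1]$. It is non-positively curved, and $\rho$ is induced by a cubical map $Y\to X$ that collapses the factors $[0,1]$.

Call the hyperplanes $Y_e\times\{1/2\}$ vertical, and the others horizontal. Vertical hyperplanes are embedded, two-sided and pairwise disjoint. Horizontal ones map to hyperplanes of $X$, so they are embedded and two-sided, and crossings between them are preserved. Every hyperplane of $\W(\rho(g))$ is the image of one of $\W(g)$. Hence $\rho$ preserves orthogonality.

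Apply Theorem \ref{shep} to the maps $Y_e\to X$, and pull the resulting cover $X'$ back to a cover $Y'$ of $Y$. The vertex spaces of $Y'$ map to $X'$ by local isometries. So a self-osculation or an inter-osculation of horizontal hyperplanes would produce one in $X'$. The edge spaces of $Y'$ embed in $X'$, hence in the vertex spaces, so no vertical hyperplane directly self-osculates. Finally, if a horizontal hyperplane inter-osculated with a vertical one, its image in $X'$ would inter-osculate with an elevation of some $Y_e$. Thus $Y'$ is special.
\end{proof}

\begin{lem}\label{A3}
Let $T$ be admissible. Let $T'$ satisfy {\rm(A1)} and {\rm(A2)}, with a complex containing that of $T$ as a locally convex subcomplex, and with a retraction $r:T'\to T$ that preserves orthogonality. Suppose that, of any two orthogonal elements of $T'$, one is conjugate into $T$. Then $T'$ is admissible.
\end{lem}

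\begin{proof}
Let $h\in T'$, and write $h^k=a_1\cdots a_m$ as in Lemma \ref{basic}(4). We may assume that each $a_j$ with $j\geq2$ is conjugate into $T$. Fix such a $j$, conjugate so that $a_j\in T$, and write $h^k=a\,a_j$. Then $r(h)^k=r(a)a_j$ with $r(a)\perp a_j$. So $a_j$ is a component of $r(h)^k$, and it has a $k$-th root $b_j$ by (A3) for $T$. The $b_j$ commute with $h$ and with each other, so $a_1=(hb_2^{-1}\cdots b_m^{-1})^k$.
\end{proof}

\subsection{Extensions of centralizers}

\begin{prop}\label{ext}
Let $T$ be admissible and let $W$ be an irreducible subgroup. Then $T'=\langle T,t\mid [t,C(W)]=1\rangle$ is an admissible extension of $T$. If $W=\langle w\rangle$, each non-trivial element of $T'$ survives under the retraction $t\mapsto w^n$ for all large $n$.
\end{prop}

\begin{proof}
The group $C(W)$ is convex-cocompact by Lemmas \ref{basic} and \ref{irr}. Proposition \ref{graph}, applied to the retraction $t\mapsto1$, gives (A1).

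An element outside $T$ can be written $g_0t^{m_1}g_1\cdots t^{m_k}g_k$ with $g_1,\dots,g_{k-1}\notin C(W)$. If $W=\langle w\rangle$, it survives under $t\mapsto w^n$ by Lemma \ref{big}(1). If $W$ is not cyclic, take $w\in W$ with $w^\perp=W^\perp$. It has infinitely many pairwise non-commuting $W$-conjugates, and by Lemma \ref{irr}(1) each of $g_1,\dots,g_{k-1}$ commutes with at most one of them. So we can send $t$ to a large power of a suitable conjugate. This proves (A2).

Vertical hyperplanes do not cross, so two orthogonal elements cannot both be hyperbolic in the Bass--Serre tree. Lemma \ref{A3} gives (A3).
\end{proof}

\begin{co}\label{generic}
Let $W$ be any subgroup of an admissible group $T$. There are an admissible extension $T'$ and an element $t\in T'$ commuting with $C_T(W)$ such that, for every $z\in W$, some retraction $T'\to T$ sends $t$ to $z$.
\end{co}

\begin{proof}
Extend successively the centralizers of the factors $W_i$ of Lemma \ref{irr}(2), and let $t$ be the product of the stable letters. Send the $i$-th stable letter to the projection of $z$ to $W_i$.
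\end{proof}

We call $t$ a \emph{generic element of $W$}.

\section{Proofs of the theorems}\label{proofs}

The proof of the next proposition occupies Section \ref{surf}. Here we take it for granted.

\begin{prop}\label{surface}
Let $\rho$ be a cocycle on a marked surface $\Sigma$ with values in an admissible group $T$, and let $H$ be the subgroup generated by its values. There are finitely many pairs $(T',\rho')$, where $T'$ is an admissible extension of $T$ and $\rho'$ is a cocycle with values in $T'$, such that:
\begin{itemize}
\item $\rho'$ has the same boundary values as $\rho$, and its values commute with $C_T(H)$;
\item for every mapping class $\tau$, there are a pair $(T',\rho')$ and a retraction $r:T'\to T$ with $r\circ\rho'=\rho\circ\tau$.
\end{itemize}
\end{prop}

\subsection{How to realize modular automorphisms}

\begin{prop}\label{modular}
Let $\Lambda$ be a splitting of $L$, and let $f:L\to T$ be a homomorphism to an admissible group. There are finitely many homomorphisms $f':L\to T'$ to admissible extensions of $T$ such that:
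\begin{itemize}
\item $f'$ agrees with $f$ on the base vertex group, and $f'(L)$ commutes with $C_T(f(L))$;
\item for every modular automorphism $\sigma$, there are some $f'$ and a retraction $r:T'\to T$ with $r\circ f'=f\circ\sigma$.
\end{itemize}
\end{prop}

\begin{proof}
Extend $f$ to the fundamental groupoid, with values in $f(L)$. We keep $f$ on the rigid vertex groups and modify it elsewhere, enlarging the target each time.

At a surface vertex, we replace the cocycle using Proposition \ref{surface}. An abelian vertex group can be written $G_v=D\oplus\Z^q$, where $D$ is the least direct summand containing the incident edge groups. We keep $f$ on $D$ and send the basis of $\Z^q$ to successive generic elements of $f(G_v)$. These commute with $f(G_v)$ and with each other. At each rigid or abelian endpoint $v$ of an edge $e$, we multiply the image of $e$ by a generic element of $f(C_{G_v}(G_e))$, which commutes with $f(G_e)$.

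The values on edge groups have not changed, so we obtain a homomorphism $f'$. All new values commute with $C_T(f(L))$. Given $\sigma$, compose the retractions that send the new values to the corresponding values of $f\circ\sigma$.
\end{proof}

\subsection{Homomorphisms to a right-angled Artin group}

\begin{prop}\label{systems}
Let $\SSS$ be a typed system. There are finitely many homomorphisms from $G_\SSS$ to admissible groups such that every homomorphism $G_\SSS\to A$ induced by a solution factors through one of them.
\end{prop}

\begin{proof}
We argue by induction on the number of subsets of $V$ contained in the type of some relator. If there are no relators, $G_\SSS$ is itself admissible. Otherwise let $S$ be maximal among the types of the relators. Let $X$ be the set of variables of type $S$, let $Y$ be the set of variables whose type is properly contained in $S$, and let $R$ be the set of relators of type $S$. By maximality, every relator involving $X$ belongs to $R$.

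\smallskip
\textbf{Step 1: lifting.} Let $\varphi$ be a solution. Let $\FF$ be the free product of $\FF_S$, $F(Y)$, and the free group on two auxiliary letters of type $S$. Extend the evaluation to $\mathrm{ev}:\FF\to F(S)$ by $y\mapsto\varphi(y)$, killing the auxiliary letters. Call \emph{elementary relators} the splitting relators and the words $y\,\lambda(\varphi(y))^{-1}$ with $y\in Y$. (If $|S|=1$, then $Y$ is empty; take $\FF_S=F(S)$ and $\lambda=\mathrm{id}$, with no elementary relators.)

Substitute $\lambda(\varphi(x))$ for each $x\in X$. By Lemma \ref{blocks}, each $r\in R$ becomes in $\FF$ a product
\begin{equation}\label{lifted}
r=\prod_i z_i\,\epsilon_i^{\pm1}z_i^{-1},
\end{equation}
where the $\epsilon_i$ are elementary relators and the number of factors is bounded independently of $\varphi$. Let $Z$ consist of $Y$, the auxiliary letters, and the blocks occurring in the $\epsilon_i$. The type of a block is its support. Each $\epsilon_i$ then has type properly contained in $S$. Up to renaming blocks, there are finitely many possibilities for these data, and we fix one.

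Let $L$ be the group generated by $Z$, $X$ and symbols $z_i$, subject to the relations \eqref{lifted}. We have a homomorphism $\tilde\varphi:L\to\FF$ that is the identity on $Z$, with $\mathrm{ev}\circ\tilde\varphi=\varphi$ on $X$. Theorem \ref{MR} writes $\tilde\varphi$ as $\psi\pi_k\sigma_{k-1}\cdots\sigma_1\pi_1$, for one of finitely many sequences ending in $L_k=F(Z)*F_n$. We fix this sequence too.

\smallskip
\textbf{Step 2: a simpler system.} Define $\SSS'$ from $\SSS$ as follows. Remove $X$ and $R$. Add the letters of $Z\setminus Y$ and a basis of $F_n$ as variables, the latter with type $S$. Add the $\epsilon_i$ as relators. Then $\varphi$ and $\mathrm{ev}\circ\psi$ define a solution $\varphi'$ of $\SSS'$. By induction, the homomorphism induced by $\varphi'$ factors as $\theta\circ\eta'$, where $\eta':G_{\SSS'}\to T$ is one of finitely many homomorphisms to admissible groups.

Let $f:L_k\to T$ be induced by $\eta'$. The generators of $L_k$ have types contained in $S$. So $f(L_k)$ commutes with $\eta'(x')$ for every variable $x'$ whose type is orthogonal to $S$.

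\smallskip
\textbf{Step 3: going back up.} Apply Proposition \ref{modular} successively to $L_{k-1},\dots,L_1$, starting with $f\circ\pi_k$. We obtain finitely many homomorphisms $f':L\to T'$ to admissible extensions of $T$, which agree with $f$ on $Z$ and whose images commute with $C_T(f(L_k))$. For one of them, some retraction $r:T'\to T$ satisfies $r\circ f'=f\pi_k\sigma_{k-1}\cdots\sigma_1\pi_1$.

Define $\eta:G_\SSS\to T'$ by $f'$ on $X$ and by $\eta'$ on the other variables. The relators of $R$ hold by \eqref{lifted}, because $f'$ kills the $\epsilon_i$. The commutation relations involving $X$ hold by Step 2. The remaining relations do not involve $X$. So $\eta$ is a homomorphism, and $\theta\circ r\circ\eta$ is the homomorphism induced by $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
Choose a finitely presented group $\hat G$ mapping onto $G$ such that every homomorphism $\hat G\to\AAA$ factors through $G$ (Section \ref{noeth}). By Corollary \ref{typed} and Proposition \ref{systems}, all homomorphisms $\hat G\to A$ factor through finitely many homomorphisms $\hat G\to T_i$ with $T_i$ admissible. Since $T_i$ is residually $\AAA$, each of these factors through $G$.
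\end{proof}

\subsection{Being a virtual retract is a first-order invariant}\label{logic}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma_0$ be a subgroup of finite index $k$ in $\Gamma$ that is a retract of a finite-index subgroup $A_0$ of $A$. Let $G_0$ be the intersection of the subgroups of index at most $k$ in $G$. It has finite index, and every homomorphism $\varphi:G\to\Gamma$ maps it into $\Gamma_0$.

Apply Theorem \ref{param} to $G_0$. Then $\varphi_{|G_0}=\theta\circ\eta_i$ for some $i$ and some $\theta:T_i\to A$. The subgroup $\theta^{-1}(A_0)$ contains $\eta_i(G_0)$ and has index at most $[A:A_0]$ in $T_i$. On this subgroup we can compose $\theta$ with the retraction onto $\Gamma_0$. So there are finitely many homomorphisms $\xi_j:G_0\to U_j$, with $U_j$ virtually compact special, such that every $\varphi_{|G_0}$ is the composition of some $\xi_j$ with a homomorphism $U_j\to\Gamma$.

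Let $\bar s$ generate $G$. As $\Gamma$ is linear, there is a finite set $R$ of relations satisfied by $\bar s$ whose solutions in $\Gamma$ all define homomorphisms $G\to\Gamma$. Let $\langle\bar y_j\mid R_j\rangle$ be a finite presentation of $U_j$. Let $u_1(\bar s),\dots,u_m(\bar s)$ generate $G_0$, and let the word $v_{j,l}(\bar y_j)$ represent $\xi_j(u_l(\bar s))$. Then $\Gamma$ satisfies the $\forall\exists$-sentence
\[\forall\bar x\ \exists(\bar y_j)_j\ \Big(R(\bar x)=1\ \Rightarrow\ \bigvee_j\big(R_j(\bar y_j)=1\ \wedge\ \bigwedge_l u_l(\bar x)=v_{j,l}(\bar y_j)\big)\Big).\]
So does $G$. Taking $\bar x=\bar s$, we obtain $j$ and $\theta:U_j\to G$ such that $\theta\circ\xi_j$ is the inclusion of $G_0$. Thus $G_0$ is a retract of the finite-index subgroup $U=\theta^{-1}(G_0)$ of $U_j$.

By \cite{HW08}, some finite-index subgroup $U'$ of $U$ is a retract of a finite-index subgroup of a right-angled Artin group. Let $G_1=\xi_j^{-1}(U')$. This is a finite-index subgroup of $G$, and a retract of the finite-index subgroup $U'\cap\theta^{-1}(G_1)$ of $U'$. Composing the retractions completes the proof.
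\end{proof}

\section{From a surface to an admissible floor}\label{surf}

It remains to prove Proposition \ref{surface}. Unless stated otherwise, curves are simple, closed and two-sided.

\subsection{Reduction to the irreducible case}

\begin{prop}\label{floor}
Let $\Sigma$ be a one-holed torus or a surface with $\chi(\Sigma)\leq-2$. Suppose that its marked points $x_j$ all lie on the boundary, or that $\Sigma$ is closed with a single marked point. Let $\rho$ be a cocycle with values in an admissible group $T$, whose boundary values $u_j$ are non-trivial. Suppose that its values lie in $H=\rho(\pi_1\Sigma)$, and that $H$ is irreducible and non-abelian. Put $P=H^\perp=C(H)$.

Let $T'$ be the group generated by $T$ and by the fundamental groupoid of $\Sigma$, with the relations that the boundary loop at $x_j$ equals $u_j$ and that all paths commute with $P$. Then $T'$ is an admissible extension of $T$.
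\end{prop}

In the closed case we put $u_1=1$. Thus $T'$ is a graph of groups with vertex groups $T$ and $\pi_1\Sigma\times P$, and edge groups $\langle u_j\rangle\times P$. Each mapping class $\tau$ defines a retraction $r_\tau:T'\to T$, equal to $\rho\circ\tau$ on paths.

\begin{proof}[Proof of Proposition \ref{surface}, assuming Proposition \ref{floor}]
Multiplying by fixed elements of $H$ at the marked points, we may assume that $H=\rho(\pi_1\Sigma)$. By Lemma \ref{irr}(2), $\rho$ is a product of cocycles $\rho_i$ with irreducible, pairwise orthogonal images $H_i$. We treat them one after another. Each $\rho_i'$ commutes with the centralizer of $H_i$ in the group built so far, hence with the earlier $\rho'_l$. So the product of the $\rho_i'$ is a cocycle, and we may assume that $H$ is irreducible.

If $H$ is cyclic, then $\rho\circ\tau$ differs from $\rho$ by a class in $H^1(\Sigma,M;H)$, where $M$ is the union of the boundary and the marked points. Take cocycles $\xi_1,\dots,\xi_q$ forming a basis of $H^1(\Sigma,M;\Z)$, and successive generic elements $t_1,\dots,t_q$ of $H$. Put $\rho'=\rho\cdot\prod t_l^{\xi_l}$.

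Now let $H$ be non-abelian. Cap off the boundary components with trivial value. Unmark all interior marked points, keeping one if the surface has become closed. For each point $y$ that we unmark, choose a path from a remaining marked point to $y$, and let $\rho'$ send it to a generic element of $H$. The original groupoid is freely generated by these paths over the new one, so it suffices to treat the new marked surface. If Proposition \ref{floor} applies to it, we use the tautological cocycle with values in $T'$.

Otherwise the surface has Euler characteristic $-1$, since $H$ is non-abelian. It is not closed, by (A2) and the fact about $x^2y^2=z^2$ in Section \ref{raag}. So it is a pair of pants, a two-holed projective plane or a one-holed Klein bottle. For these surfaces, Dehn twists along finitely many disjoint curves $c$ generate a finite-index subgroup of the mapping class group \cite{Kor02}. For each coset representative $\tau_0$, we twist $\rho\circ\tau_0$ along each $c$ by a generic element of $\langle\rho\tau_0(c)\rangle$.
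\end{proof}

The rest of the section proves Proposition \ref{floor}. We call an element $g\in H$ \emph{regular} if it is irreducible and $g^\perp=P$. Then $C(g)=\langle\sqrt g\rangle\times P$. The group $P^\perp$ meets $P$ trivially and contains the components of the elements of $H$ and their roots. Two consequences will be used repeatedly.
\begin{itemize}
\item If $g\in H$ has a component $w$ with $w^\perp\subset P$, then $g=w$ is regular.
\item A subgroup of $H$ containing a regular element is irreducible, and its orthogonal is $P$.
\end{itemize}

\subsection{Cutting the surface along regular curves}
In the next two lemmas we only assume that the boundary values are non-trivial and that $H$ is irreducible and non-abelian. To lighten the notation we sometimes omit $\rho$.

\begin{lem}\label{active}
Suppose that $\Sigma$ is a sphere with $m\geq4$ holes. There are a non-peripheral curve $c$ and a component $w$ of $\rho(c)$ such that neither side of $c$ has image contained in $C(w)$.
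\end{lem}

We call such a pair $(c,w)$ \emph{active}.

\begin{proof}
Suppose that there is no active pair. View the holes as punctures, add a base point, and write $\pi_1\Sigma=\langle u_1,\dots,u_m\mid u_1\cdots u_m\rangle$. Let $\mathcal M\leq\mathrm{Aut}(\pi_1\Sigma)$ be the pure mapping class group of this sphere with $m+1$ distinguished points. It is generated by the inner automorphisms and by the twists $\tau_c$ along non-peripheral curves of $\Sigma$.

The twist $\tau_c$ is the identity on one side of $c$ and conjugates the other side by $c$. Let $g_c$ be the product of the components of $\rho(c)$ centralized by the first side. The other components are centralized by the second side, so $\rho\circ\tau_c$ is the conjugate of $\rho$ by $g_c$. Hence, for every $\tau\in\mathcal M$, the homomorphism $\rho\circ\tau$ is the conjugate of $\rho$ by some $g(\tau)\in P^\perp$. This element is unique because $C(H)=P$. So $g:\mathcal M\to T$ is a homomorphism extending $\rho$.

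Let $w$ be a component of $\rho(u_1)$. Let $\mathcal M_1\leq\mathcal M$ be the pure braid group of the disc that is bounded by the loop $u_1$ and contains the punctures $2,\dots,m$. It fixes $u_1$, so $g(\mathcal M_1)\subset C(w)=\langle\sqrt w\rangle\times w^\perp$. The full twist in $\mathcal M_1$ is conjugation by $u_1^{\pm1}$, and its image has a non-zero coordinate in $\langle\sqrt w\rangle$. Since $\mathcal M_1$ is generated by twists along curves enclosing two punctures, the same is true of one such twist $\tau_c$. After changing $u_2,\dots,u_m$ by a braid, we may assume that $c=u_2u_3$. A power of $\sqrt w$ is then a component of $g_c$. So the outer side of $c$ centralizes $w$, and in particular $\rho(u_4)\in C(w)$.

Let $\mathcal N$ be the point-pushing subgroup of the fourth puncture, which is normal in $\mathcal M$. It is generated by the pushes around the punctures other than $1$ and $4$, which lie in $\mathcal M_1$, and by the push around the base point, which is conjugation by $u_4^{\pm1}$. Hence $g(\mathcal N)\subset C(w)$. As $\mathcal N$ contains all conjugates of $u_4$, the element $\rho(u_4)$ commutes with all $H$-conjugates of $w$. By Lemma \ref{irr}(3) it lies in $P\cap H=1$, a contradiction.
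\end{proof}

\begin{lem}\label{regular}
Suppose that $\Sigma$ is orientable and is not a pair of pants. There is a non-peripheral curve $c$ with regular image such that each component of $\Sigma\setminus c$ has non-abelian image.
\end{lem}

\begin{proof}
First suppose that the genus is positive. Non-separating curves generate $\pi_1\Sigma$, so one of them has non-trivial image. Among all non-separating curves $c$ and all components $w$ of $\rho(c)$, choose a pair with $w^\perp$ minimal. The group $\pi_1\Sigma$ is generated by $c$ and by simple loops $x$ meeting $c$ once. If $x\in C(w)$, then $x$ normalizes $w^\perp$. If not, apply Lemma \ref{big}(2) to the non-separating curves $xc^n$. For large $n$, they have a component $w'$ with $w'^\perp\subset w^\perp\cap xw^\perp x^{-1}$. By minimality and the chain condition, $x$ again normalizes $w^\perp$.

So $w^\perp$ is normalized by $H$ and commutes with all $H$-conjugates of $w$. By Lemma \ref{irr}(3), $w^\perp\subset P$, and $\rho(c)$ is regular. If $\Sigma\setminus c$ had abelian image, then $c$ would commute with its conjugate by each $x$ as above. By Lemma \ref{basic}(1), $H$ would lie in $C(w)$ and would be cyclic.

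Now suppose that $\Sigma$ is planar. Choose an active pair $(c,w)$ with $w^\perp$ minimal. Write $c=u_1\cdots u_k=(u_{k+1}\cdots u_m)^{-1}$. Let $x$ be one of $u_1,\dots,u_k$ with $x\notin C(w)$, and let $y$ be one of $u_{k+1},\dots,u_m$ with $y\notin C(w)$. After braiding on each side, we may assume that $x=u_k$ and $y=u_{k+1}$. The loops $d_n=xc^nyc^{-n}$ represent non-peripheral curves. One side of $d_n$ contains $x$ and the other contains $cx^{-1}$, and neither of these elements lies in $C(w)$. By Lemma \ref{big}(2), for large $n$ there is an active pair $(d_n,w')$ with $w'^\perp\subset w^\perp\cap xw^\perp x^{-1}$. So $x$ normalizes $w^\perp$. By symmetry every $u_i$ does, and $\rho(c)=w$ is regular as before. Both sides are non-abelian since the pair is active.
\end{proof}

For maps to free groups, the next statement is classical \cite{Sel01,CG05}.

\begin{prop}\label{pants}
Under the hypotheses of Proposition \ref{floor}, there is a non-empty multicurve $\alpha$, all of whose curves have regular image, such that each component $Q$ of $\Sigma\setminus\alpha$ has Euler characteristic $-1$ and $\rho$ is injective on $\pi_1Q$.
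\end{prop}

\begin{proof}
The fundamental group of a non-orientable surface is generated by one-sided simple loops. So we can successively remove M\"obius bands whose cores have non-trivial image, until we reach an orientable surface $\Sigma^o$. The group $H$ is obtained from the image of $\Sigma^o$ by adjoining roots. Hence this image is irreducible and non-abelian, and its orthogonal is $P$. Moreover $\Sigma^o$ is not a pair of pants.

Apply Lemma \ref{regular} repeatedly to cut $\Sigma^o$ into pairs of pants with non-abelian images, and glue the M\"obius bands back. Each resulting piece has free fundamental group of rank $2$ and non-abelian image. It embeds by Lemma \ref{basic}(1).
\end{proof}

We fix $\alpha$. A path between marked points is \emph{essential} if it is not homotopic, relative to its endpoints, into the boundary or to a point. We say that a path or a loop \emph{crosses} a multicurve if it cannot be homotoped off it.

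The surface $\Sigma$ carries a pseudo-Anosov mapping class $\phi$. For every non-empty multicurve $\gamma$, the iterates $\phi^n(\gamma)$ converge to a filling lamination and go to infinity in the arc and curve graph. This has two standard consequences, for $n$ large.
\begin{itemize}
\item[(F1)] Any given essential path crosses $\phi^n(\gamma)$.
\item[(F2)] Every essential path or non-peripheral loop disjoint from $\phi^n(\gamma)$ crosses $\alpha$ at least twice.
\end{itemize}

\subsection{The floor is residually $T$}
Let $\rho_1=\rho\circ\tau$, and let $\gamma$ be a curve with $\rho_1(\gamma)$ regular. We put an auxiliary marked point on $\gamma$ and extend $\rho_1$ with values in $H$. Let $E_\gamma$ be the extension of the centralizer of $\rho_1(\gamma)$, with stable letter $t$. Inserting $t^{\pm1}$ at each crossing with $\gamma$ defines a cocycle $\rho_1^\gamma$, and so a homomorphism $T'\to E_\gamma$. The substitution $t\mapsto\rho_1(\gamma)^n$ turns $\rho_1^\gamma$ into $\rho_1\circ\tau_\gamma^n$.

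Call a path or a loop \emph{$\gamma$-reduced} if no subpath between two consecutive crossings of $\gamma$ in opposite directions has image commuting with $\rho_1(\gamma)$. For a given path or loop in minimal position, this holds as soon as $\rho_1$ kills no element of a certain finite set of non-trivial commutators carried by $\Sigma\setminus\gamma$. By Proposition \ref{ext} and Lemma \ref{big}, the following hold when $\tau$ is replaced by $\tau\tau_\gamma^n$ with $n$ large.
\begin{itemize}
\item[(T1)] A given element of $T'$ that survives in $E_\gamma$ survives in $T$. This applies in particular to elements that survived under $r_\tau$.
\item[(T2)] A given $\gamma$-reduced path crossing $\gamma$ is sent outside a given coset $eP$.
\item[(T3)] A given $\gamma$-reduced loop crossing $\gamma$ is sent to a regular element.
\end{itemize}

\begin{lem}\label{alpha}
Suppose given finitely many non-trivial loops, paths crossing $\alpha$, and cosets $eP$. There is a product $\tau$ of twists along the curves of $\alpha$ such that $\rho\circ\tau$ kills none of the loops, sends those that cross $\alpha$ to regular elements, and sends the paths outside the cosets.
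\end{lem}

\begin{proof}
Twist along the curves $c_1,\dots,c_q$ of $\alpha$ in this order. Their images stay regular. We show by induction on $j$ that any finite set of non-trivial loops disjoint from $c_{j+1},\dots,c_q$ can be made to survive by the first $j$ twists. For $j=0$ this is Proposition \ref{pants}. For the inductive step, the earlier twists can make any given loop or path disjoint from $c_{j+1},\dots,c_q$ be $c_j$-reduced, and we apply (T1) and (T3). Finally, for each given loop or path crossing $\alpha$, apply (T3) or (T2) at the last $c_j$ that it crosses. Later twists do not affect the conclusion.
\end{proof}

\begin{prop}\label{resid}
Every non-trivial element of $T'$ survives under some $r_\tau$.
\end{prop}

\begin{proof}
We may assume that the element is not in $T$. It can then be written $g=e_0k_1e_1\cdots k_me_m$, with $m\geq1$, $e_i\in T$ and $k_i$ essential paths. We can also assume that $e_i\notin\langle u_j\rangle\times P$ whenever $k_i$ ends and $k_{i+1}$ starts at the same point $x_j$.

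The surface $\Sigma$ contains a one-holed torus or a four-holed sphere. So it contains two curves that meet once, or twice in opposite directions. Let $c,d$ be their images under a large power of $\phi$. By (F1) and (F2), each $k_i$ crosses $d$, the curve $c$ crosses $\alpha$, and every essential path disjoint from $c$ crosses $\alpha$. We shall twist along $\alpha$, then along $c$, then along $d$. We determine the conditions to impose in the reverse order.

\smallskip
\textbf{The twist along $d$.} For $1\leq i<m$, let $a$ be the subpath from the end of $k_i$ back to its last crossing with $d$. Let $a'$ be the subpath from the start of $k_{i+1}$ to its first crossing. Put $x=ada^{-1}$, $k=aa'^{-1}$ and
\[\kappa_i=[e_ik^{-1},x]\in T'.\]
Suppose that $d$ has regular image, that the $k_i$ are $d$-reduced, and that the $\kappa_i$ survive. The last condition says that the image of $a^{-1}e_ia'$ does not commute with that of $d$. So $g$ survives in $E_d$ by Britton's lemma, and (T1) concludes.

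\smallskip
\textbf{The twist along $c$.} Suppose that $\rho_1$ satisfies the following conditions.
\begin{enumerate}
\item $\rho_1(c)$ is regular.
\item The $k_i$ are $d$-reduced. The loop $d$ is $c$-reduced, and $\rho_1(d)$ does not commute with $\rho_1(c)$.
\item For each $i$, all the paths $x^sk$ with $s\in\Z$ are $c$-reduced.
\item For each $i$, if $x^sk$ does not cross $c$, then $\rho_1(x^sk)\notin e_iP$.
\end{enumerate}
We claim that $\kappa_i$ survives in $E_c$. The element $\rho_1^c(d)$ has the form $g_1t$ or $g_1tg_2t^{-1}$, with $g_1,g_2\notin C(\rho_1(c))$. It is hyperbolic in the Bass--Serre tree of $E_c$, and the pointwise stabilizer of its axis is $P$ by Lemma \ref{irr}(1). No element translates this axis by a smaller amount: in the second case the edges of the axis have alternating orientations. So its centralizer is $\langle\rho_1^c(d)\rangle\times P$, and the same holds for its conjugate $\rho_1^c(x)$.

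If $\kappa_i$ died in $E_c$, we would therefore have $\rho_1^c(x^sk)\in e_iP\subset T$ for some $s$. By (3) and Britton's lemma, $x^sk$ would not cross $c$. This contradicts (4) and proves the claim. By (T1) and (T3), a large twist along $c$ now produces the situation of the previous paragraph.

\smallskip
\textbf{The twist along $\alpha$.} The element $x$ is hyperbolic in the tree dual to $c$. Hence the paths $x^sk$ involve only finitely many subpaths between consecutive crossings of $c$, and only finitely many of them fail to cross $c$. So (2) and (3) only require finitely many non-trivial loops to survive. Condition (4) concerns finitely many paths. For an inessential one it holds by the choice of the expression of $g$, and an essential one crosses $\alpha$. Thus Lemma \ref{alpha} provides $\rho_1$ satisfying (1)--(4).
\end{proof}

\subsection{The floor is virtually special}
Consider the multiple HNN extension
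\[E=\langle T,\ t_c\ (c\in\alpha)\mid[t_c,C(\rho(c))]=1\rangle,\]
and let $\TT$ be its Bass--Serre tree. By Proposition \ref{graph}, applied to $t_c\mapsto1$, the group $E$ satisfies (A1). Inserting $t_c^{\pm1}$ at each crossing with $c$ defines a homomorphism $\sigma:T'\to E$ that is the identity on $T$.

Let $\beta=\phi^n(\alpha)$, with $n$ large enough for (F2). Let $U_j$ be the free abelian group generated by the maximal roots of the components of $u_j$. The group $U_j\times P$ is convex-cocompact in $T$. For each component $\Pi$ of $\Sigma\setminus\beta$, let $K_\Pi$ be obtained from $\pi_1\Pi$ by amalgamating $U_j$ along $\langle u_j\rangle$, for each boundary component of $\Sigma$ contained in $\Pi$. Then $T'$ has a splitting $\Delta$ with vertex groups $T$ and $K_\Pi\times P$, and with edge groups $U_j\times P$ and $\langle b\rangle\times P$ for $b\in\beta$.

\begin{lem}\label{convex}
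Let $K$ be one of the groups $K_\Pi$ or $\langle b\rangle$. Then $\sigma$ maps $K\times P$ isomorphically onto a convex-cocompact subgroup of $E$. Every non-trivial element of $K$ that is not conjugate into some $U_j$ is hyperbolic in $\TT$.
\end{lem}

\begin{proof}
\textbf{Step 1: a subtree of $\TT$.} By (F2), the multicurve $\alpha$ cuts $\Pi$ along arcs into discs and annuli, each annulus containing a boundary component of $\Sigma$. No two of these annuli are adjacent. This gives a splitting of $\pi_1\Pi$ with trivial edge groups. Replacing each $\langle u_j\rangle$ by $U_j$, we get a tree $\TT_K$ on which $K=K_\Pi$ acts cocompactly with trivial edge stabilizers. Its vertex stabilizers are trivial or conjugate to some $U_j$, and vertices with non-trivial stabilizer are not adjacent. For $K=\langle b\rangle$, let $\TT_K$ be the axis of $b$ in the tree dual to $\alpha$. In both cases there is a natural $\sigma$-equivariant map $\TT_K\to\TT$. We show that it is locally injective.

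At a vertex with trivial stabilizer, two distinct edges correspond to distinct boundary lines of the universal cover of a component $Q$ of $\Sigma\setminus\alpha$. The stabilizers of these lines do not commute, and $\rho$ is injective on $\pi_1Q$. By Lemma \ref{irr}(1), the stabilizers in $E$ of the two image edges intersect exactly in $P$. In particular these edges are distinct.

Consider a vertex with stabilizer $U_j$, and let $Q$ be the component of $\Sigma\setminus\alpha$ containing $x_j$. It is a pair of pants or a two-holed projective plane. Let $e,e'$ be edges of $\TT$ that come from boundary lines of the universal cover of $Q$, and suppose that $he=e'$ with $h\in U_j$. Then both edges come from the same boundary curve $c\in\alpha$ of $Q$. Moreover $h\in JP$, where $J$ is generated by $\rho(\pi_1Q)$ and $\sqrt{\rho(c)}$. As $h$ and $J$ lie in $P^\perp$, we have $h\in J$.

If $Q$ is a pair of pants, then $J$ is generated by $u_j$ and $\sqrt{\rho(c)}$. Otherwise $J$ is generated by $\sqrt{\rho(c)}$ and the image $a$ of a one-sided loop, with $u_j=a^2\rho(c)$ for suitable orientations. In both cases $J$ is free on these two generators by Lemma \ref{basic}(1), and $u_j$ is not a proper power in $J$. Since $h$ commutes with $u_j$, it lies in $\langle u_j\rangle$. Local injectivity now follows from the previous paragraph. Note also that $U_j\times P$ meets the stabilizer of $e$ exactly in $P$, since otherwise $u_j$ would commute with a regular element stabilizing $e$.

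So $\TT_K$ embeds in $\TT$, and $P$ fixes it pointwise. It follows that $\sigma$ is injective on $K\times P$, and the last assertion of the lemma follows too. We identify $K\times P$ with its image.

\smallskip
\textbf{Step 2: the convex hull.} The universal cover of the complex of $E$ is a tree of spaces over $\TT$. Let $\Omega$ be a $(K\times P)$-orbit of vertices lying over $\TT_K$. For an edge $e$ of $\TT_K$, let $Y_e$ be the carrier of the corresponding vertical hyperplane. We claim that the gate projection of $\Omega$ to $Y_e$ meets only finitely many $P$-orbits. Let $v$ be an endpoint of $e$, and consider the part of $\Omega$ on the same side of $e$ as $v$.

If $K_v=1$, this part consists of finitely many $P$-orbits over $v$, together with points lying beyond one of finitely many other edges $e'$ at $v$. The latter project into the projection of $Y_{e'}$ to $Y_e$. That projection is $P$-cocompact, by Step 1 and Section \ref{cubes}.

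If $K_v\neq1$, the other endpoint of each edge $e'$ at $v$ has trivial stabilizer. By the previous case, the points beyond $e'$ project to finitely many $P$-orbits in $Y_{e'}$. There are finitely many $K_v$-orbits of such edges. So these projections, together with the points of $\Omega$ over $v$, lie in a $(K_v\times P)$-cocompact convex subcomplex. Its projection to $Y_e$ is $P$-cocompact by Step 1. This proves the claim.

Consequently, for each vertex $v$ of $\TT_K$, the projection of $\Omega$ to the vertex space over $v$ lies in finitely many $(K_v\times P)$-orbits. The group $K_v\times P$ is convex-cocompact, so the convex hull of this projection is $(K_v\times P)$-cocompact. This hull is the intersection of the vertex space with the convex hull of $\Omega$, and the convex hull of $\Omega$ lies over $\TT_K$. Hence $K\times P$ acts cocompactly on the convex hull of $\Omega$.
\end{proof}

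\begin{proof}[Proof of Proposition \ref{floor}]
By Lemma \ref{convex}, Proposition \ref{graph} applies to the splitting $\Delta$ and to $\sigma:T'\to E$. So $T'$ satisfies (A1), and we can take the complex of $T$ as the vertex space of $T$. The homomorphism $\sigma$ preserves orthogonality, and so does its composition with the retraction $E\to T$. Condition (A2) follows from Proposition \ref{resid}.

To obtain (A3) from Lemma \ref{A3}, let $a\perp b$ in $T'$. Suppose first that $a$ is hyperbolic in the Bass--Serre tree of $\Delta$. Then $b$ fixes its axis pointwise, by Lemma \ref{basic}(2). This axis passes through a vertex of type $K_\Pi\times P$. The incident edge groups form a malnormal family in $K_\Pi$ modulo $P$, so $b$ is conjugate into $P\leq T$.

Suppose now that $a$ and $b$ are both elliptic, and that neither is conjugate into $T$. By Lemma \ref{convex}, both $\sigma(a)$ and $\sigma(b)$ are hyperbolic in $\TT$. This is impossible, because they are orthogonal and vertical hyperplanes do not cross. Thus $T'$ is admissible.
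\end{proof}

\begin{thebibliography}{HW08}
\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).
\bibitem[And20]{And20} S.~Andr\'e, \emph{Hyperbolicity and cubulability are preserved under elementary equivalence}, Geom. Topol. 24 (2020); arXiv:1801.09411.
\bibitem[AM15]{AM15} Y.~Antol\'in and A.~Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015).
\bibitem[Bau81]{Bau81} A.~Baudisch, \emph{Subgroups of semifree groups}, Acta Math. Acad. Sci. Hungar. 38 (1981).
\bibitem[Bau62]{Bau62} G.~Baumslag, \emph{On generalised free products}, Math. Z. 78 (1962).
\bibitem[CK15]{CK15} M.~Casals-Ruiz and I.~Kazachkov, \emph{Limit groups over partially commutative groups and group actions on real cubings}, Geom. Topol. 19 (2015).
\bibitem[CKN]{CKN} M.~Casals-Ruiz, I.~Kazachkov and J.~de la Nuez Gonz\'alez, \emph{On the elementary theory of graph products of groups}, arXiv:2106.03782.
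\bibitem[CG05]{CG05} C.~Champetier and V.~Guirardel, \emph{Limit groups as limits of free groups}, Israel J. Math. 146 (2005).
\bibitem[CW04]{CW04} J.~Crisp and B.~Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. 4 (2004).
\bibitem[DM06]{DM06} V.~Diekert and A.~Muscholl, \emph{Solvability of equations in graph groups is decidable}, Internat. J. Algebra Comput. 16 (2006).
\bibitem[Fio23]{Fio23} E.~Fioravanti, \emph{On automorphisms and splittings of special groups}, Compos. Math. 159 (2023).
\bibitem[Hag08]{Hag08} F.~Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem[HW08]{HW08} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[KM98]{KM98} O.~Kharlampovich and A.~Myasnikov, \emph{Irreducible affine varieties over a free group II}, J. Algebra 200 (1998).
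\bibitem[KM06]{KM06} O.~Kharlampovich and A.~Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006).
\bibitem[Kor02]{Kor02} M.~Korkmaz, \emph{Mapping class groups of nonorientable surfaces}, Geom. Dedicata 89 (2002).
\bibitem[Li26]{Li26} C.~Li, \emph{Virtual specialness of the double}, arXiv:2605.21734.
\bibitem[MO15]{MO15} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015).
\bibitem[MR14]{MR14} A.~Myasnikov and V.~Roman'kov, \emph{Verbally closed subgroups of free groups}, J. Group Theory 17 (2014).
\bibitem[Per11]{Per11} C.~Perin, \emph{Elementary embeddings in torsion-free hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Raz84]{Raz84} A.~Razborov, \emph{On systems of equations in a free group}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).
\bibitem[RS95]{RS95} E.~Rips and Z.~Sela, \emph{Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995).
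\bibitem[Sel01]{Sel01} Z.~Sela, \emph{Diophantine geometry over groups I: Makanin--Razborov diagrams}, Publ. Math. IH\'ES 93 (2001).
\bibitem[Sel06]{Sel06} Z.~Sela, \emph{Diophantine geometry over groups VI: the elementary theory of a free group}, Geom. Funct. Anal. 16 (2006).
\bibitem[Sel09]{Sel09} Z.~Sela, \emph{Diophantine geometry over groups VII: the elementary theory of a hyperbolic group}, Proc. Lond. Math. Soc. 99 (2009).
\bibitem[Ser89]{Ser89} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).
\bibitem[She23]{She23} S.~Shepherd, \emph{Imitator homomorphisms for special cube complexes}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[Wis21]{Wis21} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
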